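\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,booktabs}
\usepackage[a4paper,top=3cm,left=2.8cm,right=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maindefinition}[maintheorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dlog}{\operatorname{dlog}}

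\begin{document}

\title[Deligne--Lusztig varieties and their boundaries]
{Deligne--Lusztig varieties that are determined by their boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The boundary of the compactified Deligne--Lusztig variety for a Coxeter element has a Tits building as its dual complex. We prove a converse. If curves on a smooth projective surface form a thick generalized polygon, the Hodge Index Theorem bounds their self-intersection numbers. The bound is never attained in characteristic zero. If it is attained by projective lines, then the polygon comes from a finite group of Lie type in the characteristic $p$ of the ground field, and the surface maps onto the corresponding Deligne--Lusztig surface, with degree a power of $p$. We extend this to buildings of any rank. The result characterizes the Coxeter varieties of dimension $n\geq 2$, over all finite fields and for all types except ${}^2A_{2n}$ and ${}^2F_4$. No group action, Frobenius map or condition on the canonical divisor is assumed.
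\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G^F$ be a finite group of Lie type. Deligne and Lusztig \cite{DL} attached to each Weyl group element $w$ a subvariety $X(w)$ of the flag variety, on which $G^F$ acts. The basic case, investigated by Lusztig \cite{Lu}, is that of a twisted Coxeter element. Then the closure of $X(w)$ is smooth, and we call it a \emph{Coxeter variety}. The components of its boundary are indexed by the vertices of the Tits building of $G^F$, and they meet precisely when the vertices span a simplex.

G\"ortz and Schr\"oer \cite{GS} recently began to study compactified Deligne--Lusztig varieties from the point of view of classification. A recurring step in their work is to recognize such a surface from curves lying on it. For instance, they show that a $K$-trivial surface containing a certain part of the Tutte--Coxeter graph, which is the building of $\operatorname{Sp}_4(\FF_2)$, is the supersingular K3 surface with Artin invariant one in characteristic two. Dolgachev and Kond\=o \cite{DK} had characterized the same surface, among K3 surfaces, by the building of $\operatorname{PGL}_3(\FF_4)$. These results concern individual surfaces, and they assume that the place of the surface in the Enriques classification is known.

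We show that the boundary suffices, with no such assumption and for every finite field. A \emph{generalized $m$-gon of order $(q_1,q_2)$} is a bipartite graph of diameter $m$ and girth $2m$ whose vertices of the $i$-th kind have $q_i+1$ neighbours. It is \emph{thick} if $q_1,q_2\geq 2$. For $m=3$ these are the incidence graphs of finite projective planes, Desarguesian or not.

\begin{maintheorem}\label{thm:A}
(Compare Prop.\ \ref{prop:inequality}, Prop.\ \ref{prop:zero} and Thm.\ \ref{thm:main})
Let $Y$ be a smooth projective surface over an algebraically closed field $k$. Suppose it contains a simple normal crossing divisor whose dual graph is a thick generalized $m$-gon of order $(q_1,q_2)$, with $m\geq 3$. Let $-e_i$ be the smallest self-intersection number of a component of the $i$-th kind. Then $e_1,e_2>0$ and
$$
e_1e_2\ \geq\ q_1+q_2+2\sqrt{q_1q_2}\,\cos(2\pi/m).
$$
If equality holds, then $k$ has characteristic $p>0$. If moreover the components are rational, then $Y$ has a surjective morphism of $p$-power degree onto a Coxeter surface of type $A_2$, $B_2$, $G_2$, ${}^2A_3$ or ${}^3D_4$, which maps the components bijectively to the boundary curves.
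\end{maintheorem}

Thus one numerical equality forces the characteristic, the Moufang property of the polygon, and the surface up to coverings of $p$-power degree. For thirty $(-2)$-curves forming the Tutte--Coxeter graph, both sides equal four. The analogue of the equality in higher dimension is as follows.

\begin{maindefinition}
(Compare Def.\ \ref{def:extremal})
Let $E$ be a simple normal crossing divisor on a smooth projective variety $Y$ of dimension $n\geq 2$, whose dual complex is a thick irreducible spherical building of rank $n$. We call $(Y,E)$ \emph{extremal} if two conditions hold. First, the normal degrees of the one-dimensional strata depend only on their types, vanish for commuting types, and otherwise satisfy the equality in Theorem \ref{thm:A}. Second, every divisor supported on $E$ that has degree zero on these strata is numerically trivial.
\end{maindefinition}

For surfaces the second condition follows from the first.

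\begin{maintheorem}\label{thm:C}
(Compare Prop.\ \ref{prop:coxeter} and Thm.\ \ref{thm:main})
Every Coxeter variety of dimension $n\geq2$ for a simple group is extremal. Conversely, let $(Y,E)$ be extremal, with rational one-dimensional strata. Then the characteristic $p$ is positive, and there is a surjective morphism of $p$-power degree from $Y$ onto a Coxeter variety that identifies the two buildings. If $\Pic(Y)$ has no $p$-torsion, the extension of function fields is purely inseparable, and the numerical data of $E$ determine $Y$ up to birational equivalence.
\end{maintheorem}

Inseparable maps cannot be avoided, because different Coxeter elements give varieties that are universally homeomorphic but in general not isomorphic. The rationality assumption excludes exactly the types ${}^2A_{2n}$ and ${}^2F_4$, whose boundaries contain Hermitian or Suzuki curves. We do not characterize these.

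The proof has to produce a Frobenius map from intersection numbers. Each panel of the building cuts it into at least three branches, and these support fibres of a map $Y\to\PP^1$. So each chamber $c$ yields functions $t_{c,1},\ldots,t_{c,n}$, each a polynomial in the coordinate of a pencil. The functions of adjacent chambers are related by monomial exchange relations. \emph{Going once around an apartment shows that these polynomials have no critical points}, and this forces them to be $x^q-x$. The exchange relations then describe a tower of Artin--Schreier extensions that depends only on the numerical data, and is therefore the same for $Y$ and for a Coxeter variety.

Let us point out some related work. R\'emy, Thuillier and Werner \cite{RTW} and Muller \cite{Mu} used the boundary to compute the automorphisms of a given Coxeter variety. For type $A$, Achinger and Zdanowicz \cite{AZ} and Langer \cite{La} used it to obstruct liftings to characteristic zero. For $m=3$ our theorem is akin to the work of Evans and Hrushovski \cite{EH} on projective planes in algebraically closed fields. That three disjoint proportional divisors give a fibration is an idea we take from Totaro \cite{To} and Pereira \cite{Pe}. Our divisors come from the reflection representation of Curtis, Iwahori and Kilmoyer \cite{CIK}, and the exchange relations resemble the $Y$-systems of \cite{FZ}.

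Section \ref{sec:divisors} constructs the divisors attached to panels, proves the inequality, and shows that Coxeter varieties are extremal. Section \ref{sec:pencils} states the structure result and constructs the pencils. Section \ref{sec:as} derives the Artin--Schreier equations and treats characteristic zero. In Section \ref{sec:exchange} we determine the exchange relations and the possible parameters, and in Section \ref{sec:proof} we finish the proof.

\section{Divisors supported on a building}\label{sec:divisors}

\subsection{Building configurations}
Let $k$ be an algebraically closed field of characteristic exponent $p\geq 1$. Let $Y$ be a smooth connected projective variety of dimension $n\geq 2$, and $E=\sum_vE_v$ a simple normal crossing divisor whose strata $E_\sigma=\bigcap_{v\in\sigma}E_v$ are connected or empty. We call $(Y,E)$ a \emph{building configuration} if the sets $\sigma$ with $E_\sigma\neq\varnothing$ form a thick irreducible spherical building $\Delta$ of rank $n$. Then chambers $c$ give points $E_c$, and panels $P$ give curves $E_P$. The configuration is \emph{rational} if all $E_P$ are projective lines.

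We refer to \cite{AB} for buildings. Let $W$ be the Coxeter group of $\Delta$, with generators $s_1,\ldots,s_n$, Coxeter matrix $(m_{ij})$ and longest element $w_0$, and let $\delta(c,d)\in W$ be the Weyl distance. An \emph{$i$-panel} is a panel with no vertex of type $i$. It lies in $q_i+1\geq 3$ chambers. By the theorem of Feit and Higman \cite{FH} we have $m_{ij}\in\{2,3,4,6,8\}$ for $i\neq j$. If $m_{ij}=3$ then $q_i=q_j$. Put
$$
\theta_{ij}=q_i+q_j+2\sqrt{q_iq_j}\,\cos(2\pi/m_{ij}).
$$
For an $i$-panel $P$ and a chamber $d$, let $\pr_P(d)$ be the chamber on $P$ nearest to $d$. A chamber $c\supset P$ equals $\pr_P(d)$ if and only if $\ell(s_i\delta(c,d))>\ell(\delta(c,d))$. In this case $\delta(c',d)=s_i\delta(c,d)$ for all other chambers $c'\supset P$.

If a simplex $\sigma$ lacks exactly the types $i$ and $j$, the panels and chambers containing it are the vertices and edges of a generalized $m_{ij}$-gon. For $m_{ij}\geq 3$, the surface $E_\sigma$ with its curves $E_P$ is again a building configuration.

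\begin{definition}\label{def:extremal}
A building configuration is \emph{extremal} if the following holds.
\begin{itemize}
\item[(E1)] There are integers $e_{ij}$, $i\neq j$, with $(E_v\cdot E_P)=-e_{ij}$ whenever $P$ is an $i$-panel and $v$ is its vertex of type $j$. They satisfy
\begin{equation}\label{eq:extremal}
e_{ij}=0\ \text{ if } m_{ij}=2,\qquad e_{ij}>0\ \text{ and }\ e_{ij}e_{ji}=\theta_{ij}\ \text{ if } m_{ij}\geq 3.
\end{equation}
\item[(E2)] Every $\QQ$-divisor supported on $E$ that has degree zero on all curves $E_P$ is numerically trivial.
\end{itemize}
\end{definition}

For an $\RR$-divisor $M$ supported on $E$ and a chamber $c$, let $M(c)\in\RR^n$ list the coefficients of $M$ at the vertices of $c$, ordered by type. Given real numbers $e_{ij}$, we call $M$ \emph{balanced} if
\begin{equation}\label{eq:balanced}
\sum_{c'\supset P}M(c')_i=\sum_{j\neq i}e_{ij}M(c)_j
\end{equation}
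for every $i$-panel $P$ and chamber $c\supset P$. If the $-e_{ij}$ are the normal degrees, as in (E1), this says that $(M\cdot E_P)=0$ for all $P$.

\subsection{The reflection representation}
Let $e_{ij}$ be real numbers, and $\epsilon_1,\ldots,\epsilon_n$ the standard basis of $\RR^n$. Let $R_i$ be the automorphism of $\RR^n$ that replaces the $i$-th coordinate $\mu_i$ by $(\sum_{j\neq i}e_{ij}\mu_j-\mu_i)/q_i$ and keeps the others. Thus
$$
R_i\epsilon_i=-q_i^{-1}\epsilon_i\qquad\text{and}\qquad R_i\epsilon_j=\epsilon_j+q_i^{-1}e_{ij}\epsilon_i.
$$
Fix $i\neq j$, and apply $R_j,R_i,R_j,\ldots$ successively to $\epsilon_i$. Write $y_0=0$, $y_1=1$, and let $y_2,y_3,\ldots$ be the new coordinates produced at each step. Then $y_2=e_{ji}/q_j$ and $y_3=(e_{ij}e_{ji}-q_j)/q_iq_j$. Put $\rho=\sqrt{q_iq_j}$, and choose a complex number $\phi$ with $e_{ij}e_{ji}=q_i+q_j+2\rho\cos\phi$. On the plane $V=\RR\epsilon_i+\RR\epsilon_j$, the map $R_iR_j$ has trace $2\rho^{-1}\cos\phi$ and determinant $\rho^{-2}$. The Cayley--Hamilton Theorem gives
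\begin{equation}\label{eq:sines}
y_{2r}=\frac{y_2}{\rho^{r-1}}\cdot\frac{\sin r\phi}{\sin\phi},\qquad
y_{2r+1}=\frac{1}{\rho^{r}}\cdot\frac{\sin(r+1)\phi+\sqrt{q_i/q_j}\,\sin r\phi}{\sin\phi},
\end{equation}
where the quotients are read as polynomials in $\cos\phi$.

\begin{lemma}\label{lem:braid}
Assume \eqref{eq:extremal}, and write $m=m_{ij}$.
\begin{enumerate}
\item We have $y_1,\ldots,y_{m-1}>0$ and $y_m=0$.
\item The $R_i$ satisfy the braid relations. So $R_w=R_{i_r}\cdots R_{i_1}$ does not depend on the reduced expression $w=s_{i_1}\cdots s_{i_r}$.
\item If $\ell(s_iw)>\ell(w)$, all coordinates of $R_w\epsilon_i$ are non-negative.
\end{enumerate}
\end{lemma}

\proof
For $m=2,3$ assertion (1) follows from the values of $y_2,y_3$. For even $m\geq 4$ it follows from \eqref{eq:sines} with $\phi=2\pi/m$.

The common fixed space of $R_i$ and $R_j$ is a complement to $V$, because $e_{ij}e_{ji}<(q_i+1)(q_j+1)$. By symmetry it thus suffices to check the braid relation on $\epsilon_i$. By (1), the $m-1$ steps $R_j,R_i,\ldots$ send $\epsilon_i$ to $y_{m-1}\epsilon_l$, where $l=i$ for even $m$ and $l=j$ for $m=3$. One side of the relation applies $R_l$ after these steps, and the other applies $R_i$ before them. Since $q_l=q_i$, both give $-q_i^{-1}y_{m-1}\epsilon_l$.

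For (3) we use induction on $\ell(w)$, as for root systems (\cite{Hu}, Section 5.4). Suppose $w\neq 1$, and choose $j$ with $\ell(s_jw)<\ell(w)$. Write $w=w'w''$, where $w'\in\langle s_i,s_j\rangle$ and $w''$ is the shortest element of the coset $\langle s_i,s_j\rangle w$. Then $w'=s_js_i\cdots$ has length between $1$ and $m-1$. By (1), the vector $R_w\epsilon_i=R_{w''}R_{w'}\epsilon_i$ is a non-negative combination of $R_{w''}\epsilon_i$ and $R_{w''}\epsilon_j$, and the induction hypothesis applies to both.
\qed

\subsection{The branches of a panel}
Put $\kappa_{ij}=q_je_{ij}/q_i$.

\begin{proposition}\label{prop:branches}
Let $e_{ij}$ be real numbers satisfying \eqref{eq:extremal}. For each $i$-panel $P$ and chamber $c\supset P$ there is an effective $\RR$-divisor $\Phi_{P,c}$ supported on $E$ with
\begin{equation}\label{eq:branch}
\Phi_{P,c}(d)=
\begin{cases}
R_{\delta(c,d)}\epsilon_i\neq 0&\text{if $\pr_P(d)=c$;}\\
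0&\text{otherwise.}
\end{cases}
\end{equation}
For fixed $P$ their supports are pairwise disjoint, and their differences are balanced. The divisors
$$
T_{c,i}=\sum_{c'\supset P,\ c'\neq c}\Phi_{P,c'}-q_i\Phi_{P,c}
$$
satisfy, for distinct chambers $c,c'\supset P$ and $j\neq i$,
\begin{equation}\label{eq:exchange divisors}
\begin{aligned}
T_{c',i}-T_{c,i}&=-(q_i+1)(\Phi_{P,c'}-\Phi_{P,c}),\\
T_{c',j}-T_{c,j}&=\kappa_{ij}(\Phi_{P,c'}-\Phi_{P,c}).
\end{aligned}
\end{equation}
\end{proposition}

\proof
Define $M_{c,i}$ by $M_{c,i}(d)=R_{\delta(c,d)}\epsilon_i$. Adjacent chambers assign the same coefficients to their common vertices, so this is a well-defined divisor. On an $l$-panel, the chamber nearest to $c$ has some value $\mu$, and the other $q_l$ chambers have the value $R_l\mu$. Hence $M_{c,i}$ is balanced.

If $\pr_P(d)=c$, then $M_{c,i}(d)\geq 0$ by Lemma \ref{lem:braid}. If $\pr_P(d)=c'\neq c$, then $M_{c,i}(d)=-q_i^{-1}R_{\delta(c',d)}\epsilon_i\leq 0$. So the positive part $\Phi_{P,c}$ of $M_{c,i}$ satisfies \eqref{eq:branch}, and $T_{c,i}=-q_iM_{c,i}$. Components of $E$ that meet belong to a common chamber, so the supports are disjoint. The first formula in \eqref{eq:exchange divisors} is immediate from the definition, and it shows that the differences are balanced.

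For the second formula, evaluate $M_{c,j}-M_{c',j}$ at a chamber $d$. If $\pr_P(d)\neq c,c'$, then $\delta(c,d)=\delta(c',d)$ and the value is zero. If $\pr_P(d)=c'$, the value is $R_{\delta(c',d)}(R_i\epsilon_j-\epsilon_j)=q_i^{-1}e_{ij}\Phi_{P,c'}(d)$. The case $\pr_P(d)=c$ is symmetric. Now multiply by $q_j$.
\qed

\medskip
We record three consequences of \eqref{eq:branch}.
\begin{itemize}
\item[(B1)] We have $(\Phi_{P,c}\cdot E_P)=1$.
\item[(B2)] A curve $E_{P'}$ meets $\Supp\Phi_{P,c}$ if and only if $\pr_P(d)=c$ for some chamber $d\supset P'$.
\item[(B3)] Let $n=2$, and suppose that $P'$ has distance $0<r<m_{12}$ from $P$ in the polygon. Then $E_{P'}$ occurs in one of the $\Phi_{P,c}$, with coefficient $y_r>0$.
\end{itemize}

\subsection{The inequality for surfaces}

\begin{proposition}\label{prop:inequality}
Let $(Y,E)$ be a building configuration with $n=2$, and let $-e_i$ be the minimum of $E_P^2$ over the $i$-panels $P$. Then $e_1,e_2>0$ and $e_1e_2\geq\theta_{12}$. If equality holds, the configuration is extremal, with $e_{12}=e_1$ and $e_{21}=e_2$.
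\end{proposition}

\proof
Suppose that $\tilde e_1\geq e_1$ and $\tilde e_2\geq e_2$ are positive real numbers with product $\theta_{12}$, and form the divisors $\Phi_{P,c}$ with $e_{12}=\tilde e_1$ and $e_{21}=\tilde e_2$. Write $\tilde e_{P'}=\tilde e_i$ for an $i$-panel $P'$. If we had $E_{P'}^2=-\tilde e_{P'}$ for all $P'$, then $\Phi_{P,c}^2=\Phi_{P,c}\cdot(\Phi_{P,c}-\Phi_{P,c'})$ would vanish. So for $\Phi_{P,c}=\sum\mu_{P'}E_{P'}$ the actual value is
$$
\Phi_{P,c}^2=\sum_{P'}(\tilde e_{P'}+E_{P'}^2)\,\mu_{P'}^2\geq 0.
$$
By the Hodge Index Theorem, two disjoint non-zero effective divisors with non-negative squares both have square zero. Every component of $E$ occurs in some $\Phi_{P,c}$, hence $E_{P'}^2=-\tilde e_{P'}$ for all $P'$. If one of the asserted inequalities failed, we could choose $\tilde e_1>e_1$ or $\tilde e_2>e_2$, a contradiction.

In the case of equality, the choice $\tilde e_i=e_i$ proves (E1). A divisor $M$ as in (E2) has $M^2=0$ and is orthogonal to $\Phi_{P,c}+\lambda E_P$. By (B1) the latter has positive square for small $\lambda>0$. Thus $M$ is numerically trivial.
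\qed

\subsection{Coxeter varieties}\label{subsec:coxeter}
Suppose $p>1$. Let $G$ be a simple adjoint group over $\overline{\FF}_p$, with a Frobenius map or Suzuki--Ree isogeny $F$ that has $n\geq 2$ orbits on the simple reflections. Let $w$ be a product of representatives for the orbits. Write $X$ for the closure of $X(w)$ in the flag variety, base-changed to $k$, and $D=\sum D_v$ for its boundary. We use the following facts.
\begin{itemize}
\item[(C1)] The pair $(X,D)$ is a building configuration for the building of $G^F$, and is defined over a finite field. Each stratum is the Coxeter variety for a Levi quotient and the corresponding subword of $w$. The configuration is rational unless the type is ${}^2A_{2n}$ or ${}^2F_4$. See \cite{Lu}, (1.17), and also \cite{GS}, Sections 1.8 and 1.9, or \cite{Mu}, Section 1.1 and Lemma 2.4.
\item[(C2)] Let $U$ be the unipotent radical of an $F$-stable Borel group. Then $U^F$ acts freely on $X(w)$, with quotient $\GG_m^n$. The analogous statement holds for the Levi quotients, so all open strata are affine. See \cite{Lu}, (2.6)--(2.8).
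\end{itemize}
The group $U^F$ fixes a chamber $c_0$. It acts transitively on the chambers at any given Weyl distance from $c_0$, and simply transitively on the opposite ones.

\begin{proposition}\label{prop:coxeter}
The configuration $(X,D)$ is extremal.
\end{proposition}

\proof
The group $G^F$ is transitive on chambers, so the normal degrees $-e_{ij}$ depend only on the types. Let $H$ be the $\QQ[G^F]$-module of balanced $\QQ$-divisors, and $H_0\subset H$ the submodule of those having a principal multiple. By \eqref{eq:balanced}, each $M\in H^{U^F}$ satisfies $M(d)=R_{i_r}\cdots R_{i_1}M(c_0)$ for every reduced expression $\delta(c_0,d)=s_{i_1}\cdots s_{i_r}$. So $M\mapsto M(c_0)$ embeds $H^{U^F}$ into $\QQ^n$. The coordinates of the torus in (C2) give $n$ independent invariant elements of $H_0$. Hence the embedding is bijective, and $H^{U^F}\subset H_0$.

A non-zero submodule of $H$ contains some $M$ with $M(c_0)\neq 0$, and the average of $M$ over $U^F$ is non-zero. So every non-zero submodule meets $H_0$. As $H$ is semisimple, we get $H=H_0$, which proves (E2).

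The bijection also shows that the $R_i$ satisfy the braid relations. Apply the relation of length $m=m_{ij}$ to $\epsilon_i$, and compare the coordinates in which $y_m$ appears. This gives $y_m=-y_m/q_i$, so $y_m=0$. For $m=2$ this means $e_{ji}=0$, and for $m=3$ it means $e_{ij}e_{ji}=\theta_{ij}$. For even $m\geq4$, Proposition \ref{prop:inequality} for a two-dimensional stratum gives $y_2>0$ and $e_{ij}e_{ji}\geq\theta_{ij}$. By \eqref{eq:sines}, the largest value of $\cos\phi$ with $y_m=0$ is $\cos(2\pi/m)$, so equality holds. Positivity of the $e_{ij}$ for $m\geq3$ is part of Proposition \ref{prop:inequality}.
\qed

\section{Pencils attached to panels}\label{sec:pencils}

\subsection{Statement of the structure result}

\begin{theorem}\label{thm:main}
Let $(Y,E)$ be a rational extremal building configuration over $k$. Then $p>1$, and there is a Coxeter variety $(X,D)$ of type other than ${}^2A_{2n}$ and ${}^2F_4$, an identification of its building with $\Delta$, and a surjective morphism $h\colon Y\to X$, with the following properties.
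\begin{enumerate}
\item The degree of $h$ is a power of $p$, and $h^{-1}(D_v)=E_v$ as sets, for every vertex $v$.
\item If $\Pic(Y)$ has no element of order $p$, then $k(X)\subset k(Y)$ is purely inseparable, and up to $k$-isomorphism the field $k(Y)$ depends only on the numbers $m_{ij}$, $q_i$, $e_{ij}$.
\end{enumerate}
\end{theorem}

The proof is completed in Section \ref{sec:proof}. Until then $(Y,E)$ is rational and extremal, except in Section \ref{subsec:zero}.

\subsection{Construction of the pencils}
By (E2), the $\QQ$-divisors $\Phi_{P,c}$ for fixed $P$ are numerically equivalent. Being effective and disjoint, they are nef.

\begin{lemma}\label{lem:albanese}
Every numerically trivial divisor on $Y$ has a principal multiple.
\end{lemma}

\proof
We have to show that the Albanese map is constant. Let $A$ be the pullback of an ample class. We check that $A$ is numerically trivial on each stratum $S=E_\sigma$, including $Y$, by induction on $r=\dim S$. For $r=1$ this holds because $S$ is rational.

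For $r\geq 2$, choose a chamber $c\supset\sigma$ and two of its panels $P\neq P'$ containing $\sigma$. Then $\Phi_{P,c}$ and $\Phi_{P',c}$ restrict to nef divisors on $S$ that are supported on smaller strata. By (B1) and (B2) they have degrees $(1,0)$ and $(0,1)$ on $(E_P,E_{P'})$, so they are not proportional. For an ample class $H$, the form $(a\cdot b\cdot H^{r-2})$ on the numerical classes of $S$ is hyperbolic. By induction, the nef class $A|_S$ is orthogonal to our two nef classes. Hence it is zero.
\qed

\begin{proposition}\label{prop:pencil}
For each panel $P$ there is a morphism $f_P\colon Y\to\PP^1$ with connected fibres and a power $n_P$ of $p$ such that each $n_P\Phi_{P,c}$ is a fibre. If $\pr_P$ maps the chambers on a panel $P'$ bijectively to those on $P$, then $E_{P'}\to\PP^1$ is finite and purely inseparable.
\end{proposition}

\proof
By the lemma, suitable multiples $N\Phi_{P,c}$ are linearly equivalent. Two of them define a morphism to $\PP^1$, and we let $f_P\colon Y\to\Gamma$ be its Stein factorization. Since $f_{P*}\cO_Y=\cO_\Gamma$, each $N\Phi_{P,c}$ is the preimage of an effective divisor on $\Gamma$.

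Let $P'$ be as in the statement. By (B2), the curve $E_{P'}$ meets each of the disjoint sets $\Supp\Phi_{P,c}$. So it lies in none of them, and it dominates $\Gamma$. It meets $\Supp\Phi_{P,c}$ only in the point $E_d$ with $d\supset P'$ and $\pr_P(d)=c$. Therefore $\Gamma\simeq\PP^1$, each support is a single fibre, and $E_{P'}\to\Gamma$ is totally ramified over at least three points. Its separable degree $s$ satisfies $2s-2\geq 3(s-1)$ by the Hurwitz formula, so $s=1$. All this applies to $P'=P$, and (B1) shows that $n_P=\deg(E_P/\Gamma)$ has the required property.
\qed

\medskip
We call the $n_P\Phi_{P,c}$ the \emph{marked fibres} of $f_P$. Every point $E_d$ lies in one of them.

Let $L$ be the perfect closure of $k(Y)$. Its non-zero elements have divisors with coefficients in $\ZZ[1/p]$. For a coordinate $z$ on the target of $f_P$, put $k_P=k(z^{1/n_P})\subset L$. Restriction identifies $k_P$ with the function field of $E_P$. A generator $x$ of $k_P$ with pole $E_c$ and zero $E_{c'}$ is called a \emph{coordinate with pole $c$ and zero $c'$}. Its divisor on $Y$ is $\Phi_{P,c'}-\Phi_{P,c}$.

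If $P$ is an $i$-panel, let $t_{c,i}\in k_P$ be a polynomial of degree $q_i$ in $x$ with simple zeros at the chambers on $P$ other than $c$. Its divisor is $T_{c,i}$. From \eqref{eq:exchange divisors} we get $\kappa_{ij}\in\ZZ[1/p]$ and the \emph{exchange relations}
\begin{equation}\label{eq:exchange}
t_{c',i}\in k^\times\cdot t_{c,i}\,x^{-(q_i+1)},\qquad
t_{c',j}\in k^\times\cdot t_{c,j}\,x^{\kappa_{ij}}\quad(j\neq i).
\end{equation}

\subsection{The map attached to a chamber}
Let $Q$ be the number of chambers opposite to a given one. It is the product of the $q_i$ along a reduced expression for $w_0$.

\begin{lemma}\label{lem:degree}
There are numbers $a_i\in p^\ZZ$, depending only on $m_{ij},q_i,e_{ij}$, such that the following holds for each chamber $c$.
\begin{enumerate}
\item The divisors $a_i^{-1}T_{c,i}$ have integer coefficients.
\item The common zeros of $t_{c,1},\ldots,t_{c,n}$ are the points $E_d$ with $d$ opposite to $c$. The only chamber whose point is a common pole is $c$.
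\item If $N_i\in p^\ZZ$ satisfy $t_{c,i}^{N_i}\in k(Y)$, these functions define a surjective morphism $Y\to(\PP^1)^n$ of degree $Q\prod_ia_iN_i$.
\end{enumerate}
\end{lemma}

\proof
Let $d$ be opposite to $c$, and write $w_0s_iw_0=s_{i^*}$. The $i^*$-panel $P'$ of $d$ is opposite to the $i$-panel $P$ of $c$, so $\pr_P$ is bijective on its chambers. Thus the vertices of $P'$ occur in no marked fibre of $f_P$, and $T_{c,i}(d)=R_{s_iw_0}\epsilon_i$ has the form $a_i\epsilon_{i^*}$. Here $a_i=\deg(f_P|_{E_{P'}})/n_P$ lies in $p^\ZZ$, by Proposition \ref{prop:pencil}. All other values of $T_{c,i}$ arise from $T_{c,i}(d)$ by applying the maps $R_l^{-1}$. These have integer entries, which gives (1).

The point $E_d$ is a zero of $t_{c,i}$ if $\ell(s_i\delta(c,d))<\ell(\delta(c,d))$, and a pole otherwise. This proves (2) for the points $E_d$. Now take any common zero, and let $\sigma$ be the set of components through it. By \eqref{eq:branch}, all chambers containing $\sigma$ are opposite to $c$. Every panel lies in a chamber that is not opposite to $c$, so $\sigma$ is a chamber.

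The functions in (3) have disjoint divisors of zeros and poles, so they define a morphism. Its fibre over the origin consists of $Q$ points, each of length $\prod a_iN_i$. Over a neighbourhood of the origin the morphism is therefore finite and flat of the stated degree.
\qed

\section{Artin--Schreier equations}\label{sec:as}

\subsection{Going around an apartment}\label{subsec:apartment}
In this subsection $n=2$ and $m=m_{12}$. Fix a panel $P$, two chambers $c\neq c'$ on it, and a point $\xi\in E_P$ that is not one of the points $E_d$.

\begin{lemma}\label{lem:apartment}
There is an irreducible curve $Z$ in the fibre of $f_P$ through $\xi$, and a cycle of length $2m$ in the polygon containing $c$ and $c'$, such that $f_{P'}$ is non-constant on $Z$ for all vertices $P'\neq P$ of the cycle.
\end{lemma}

\proof
Let $Z$ be a component of the fibre passing through $\xi$. It is not a component of $E$, because those meet marked fibres of $f_P$. So $f_{P'}$ is non-constant on $Z$ as soon as $Z$ meets a marked fibre of $f_{P'}$. Since $Z$ meets $E_P$, (B3) shows that this happens for all $P'$ at distance $1,\ldots,m-1$ from $P$.

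In particular, $Z$ meets all marked fibres for a neighbour of $P$. So it meets a curve $E_B$ with $B\neq P$. This curve is not contained in a marked fibre of $f_P$, hence $B$ has distance $m$ from $P$. By thickness, there is another vertex $B'$ at distance $m$ from $P$ that has distance $2<m$ from $B$. By (B3), the map $f_{B'}$ is non-constant on $Z$. The two shortest paths from $P$ to $B'$ that begin with $c$ and $c'$ form the required cycle.
\qed

\begin{lemma}\label{lem:critical}
Let $P$ be an $i$-panel, and $x$ a coordinate with pole $c$ and zero $c'$. Then the element $\dlog x/\dlog t_{c,i}$ of $k_P$ is regular at $\xi$.
\end{lemma}

\proof
We may assume $i=1$. Choose $b\in p^\ZZ$ such that $b\kappa_{12}$ is an integer prime to $p$. As $\kappa_{12}\kappa_{21}=e_{12}e_{21}$ is an integer and $\kappa_{21}\in\ZZ[1/p]$, the number $b^{-1}\kappa_{21}$ is an integer as well. For the duration of this proof, we replace the fields, coordinates and polynomials of all $2$-panels by their $b$-th powers. Then \eqref{eq:exchange} holds with the integer exponents $\kappa=b\kappa_{12}$ and $b^{-1}\kappa_{21}$, and $\kappa$ is non-zero in $k$.

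Let $L_0\subset L$ be generated by the fields $k_{P'}$ of all panels. Each $t_{d,j}$ has simple zeros, so the field of the $j$-panel of $d$ is separable over $k(t_{d,j})$. Using \eqref{eq:exchange} along galleries, we see that $L_0$ is finite and separable over $k(t_{d,1},t_{d,2})$, for every chamber $d$. These two functions are algebraically independent by Lemma \ref{lem:degree}. So the forms $\eta_{d,j}=\dlog t_{d,j}$, $j=1,2$, are a basis of $\Omega^1_{L_0/k}$.

Take $Z$ and the cycle from Lemma \ref{lem:apartment}. The order of vanishing along $Z$ extends to a valuation of $L$. Let $\cO\subset L_0$ be the resulting valuation ring, and put
$$
\Lambda_d=\cO\,\eta_{d,1}+\cO\,\eta_{d,2}\subset\Omega^1_{L_0/k}.
$$
Let $d,d'$ be consecutive edges of the cycle, meeting in a $j$-panel $P'\neq P$. Let $x'$ be a coordinate with pole $d$ and zero $d'$. Since $f_{P'}$ is non-constant on $Z$, we have $k_{P'}^\times\subset\cO^\times$. Hence $\eta_{d,j}$, $\eta_{d',j}$ and $\dlog x'$ all generate the $\cO$-module $\cO\,dx'$. By \eqref{eq:exchange}, the remaining generators of $\Lambda_d$ and $\Lambda_{d'}$ differ by an integer multiple of $\dlog x'$. Thus $\Lambda_d=\Lambda_{d'}$.

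Going from $c$ to $c'$ the long way round, we obtain $\Lambda_c=\Lambda_{c'}$. Therefore $\kappa\dlog x=\eta_{c',2}-\eta_{c,2}$ lies in $\Lambda_c$. This form is a multiple of the basis vector $\eta_{c,1}$, so $\dlog x/\eta_{c,1}\in\cO$. Finally, $\cO\cap k_P$ is the local ring of $\xi$.
\qed

\subsection{The marked points}
Now let $n\geq 2$ be arbitrary.

\begin{proposition}\label{prop:marked}
We have $p>1$, and each $q_i$ is a power of $p$. For each $i$-panel $P$ there is an isomorphism $E_P\simeq\PP^1$ under which the points $E_c$, $c\supset P$, become $\PP^1(\FF_{q_i})$.
\end{proposition}

\proof
As $\Delta$ is irreducible, $E_P$ lies in a two-dimensional stratum with $m_{ij}\geq 3$. This stratum is extremal by Proposition \ref{prop:inequality}, so we may assume $n=2$.

Write $q=q_i$, and let $x$ be a coordinate with pole $c$ and zero $c'$. Take $t_{c,i}=t(x)$ monic. By Lemma \ref{lem:critical}, the function $t/(xt')$ has no pole at points of the affine line where $t\neq 0$. The roots of $t$ are simple, so the derivative $t'$ has no roots at all. Thus $t'=\gamma$ is a non-zero constant. Since $t$ has degree $q\geq 2$, we get $p>1$ and $p\mid q$.

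The same applies to the chamber $c'$ and the coordinate $z=1/x$, for which the polynomial is $z^{q+1}t(1/z)$. Its derivative $z^qt(1/z)-\gamma z^{q-1}$ is therefore constant, and this means $t(x)=x^q+\gamma x$. We may also replace $x$ by $x-\alpha$ for a root $\alpha\neq 0$ of $t$, and get $t(x+\alpha)=x^q+\gamma x$. Hence $(x+\alpha)^q=x^q+\alpha^q$, so $q$ is a power of $p$. After rescaling $x$ we have $\gamma=-1$.
\qed

\subsection{Characteristic zero}\label{subsec:zero}
Here rationality is not needed.

\begin{proposition}\label{prop:zero}
There is no extremal building configuration in characteristic zero.
\end{proposition}

\proof
Suppose there is one. We may assume that $n=2$ and that $k$ is the field of complex numbers. By \cite{To}, Theorem 2.1, three or more pairwise disjoint connected effective divisors with proportional cohomology classes are rational multiples of fibres of a morphism with connected fibres onto a smooth curve. So the $\Phi_{P,c}$ define $f_P\colon Y\to\Gamma_P$. By (B1) and (B2), the curve $E_P$ dominates $\Gamma_P$.

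For $j\neq i$, the divisors $T_{c,j}$ and $T_{c',j}$ in \eqref{eq:exchange divisors} are pulled back along maps that contract $E_P$, by (B3). Hence $\Phi_{P,c'}-\Phi_{P,c}$ is trivial in $\Pic(E_P)\otimes\QQ$, and the differences of marked points on $\Gamma_P$ are torsion. So $x$ and $t_{c,i}$ exist as elements of $k(\Gamma_P)^\times\otimes\QQ$. Their logarithmic differentials are well-defined, and satisfy the relations obtained from \eqref{eq:exchange}.

The proofs in Section \ref{subsec:apartment} now apply with $k_P=k(\Gamma_P)$ and $L_0=k(Y)$. Indeed, $\eta_{d,1},\eta_{d,2}$ form a basis because the two pencils are distinct and the characteristic is zero. So $\dlog x/\dlog t_{c,i}$ is regular at all unmarked points of $\Gamma_P$. It is also regular at the marked points, where the denominator has simple poles. Hence it is constant. But it has value $1$ at $c'$, and value $0$ at any third marked point, a contradiction.
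\qed

\section{Exchange relations and parameters}\label{sec:exchange}

\subsection{The constants}
Call a coordinate $x$ for an $i$-panel \emph{admissible} if it maps the points $E_c$ on the panel to $\PP^1(\FF_{q_i})$. An admissible coordinate with pole $c$ is unique up to $x\mapsto\alpha x+\beta$ with $\alpha\in\FF_{q_i}^\times$ and $\beta\in\FF_{q_i}$. From now on we put
$$
t_{c,i}=x^{q_i}-x,
$$
which is well-defined up to $\FF_{q_i}^\times$.

\begin{lemma}\label{lem:constants}
For every admissible coordinate $x$ with pole $c$ and zero $c'$ on an $i$-panel $P$, we have
$$
t_{c',i}\in\FF_{q_i}^\times\cdot t_{c,i}\,x^{-(q_i+1)},\qquad
t_{c',j}\in\FF_{q_j}^\times\cdot t_{c,j}\,x^{\kappa_{ij}}\quad(j\neq i).
$$
\end{lemma}

\proof
The first relation holds because $1/x$ is admissible. For the second, write $t_{c',j}=\lambda t_{c,j}x^{\kappa_{ij}}$ with $\lambda\in k^\times$. We compute $\lambda$ on a suitable boundary curve.

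Work in the $m$-gon of type $\{i,j\}$ containing $c$, where $m=m_{ij}\geq2$. Let $A,A'$ be the $j$-panels of $c,c'$, and let $c''\supset P$ be the chamber where $x=1$. Choose a path of length $m-1$ without backtracking that starts at $P$ with the edge $c''$. Call its endpoint $B$ and its last edge $d$. All chambers on $B$ are mapped to $c''$ by $\pr_P$. So $E_B$ meets only one marked fibre of $f_P$, and $x=1$ on $E_B$.

The vertex $B$ has distance $m$ from $A$ and from $A'$. Hence $\pr_A$ and $\pr_{A'}$ are bijective on its chambers, with $\pr_A(d)=c$ and $\pr_{A'}(d)=c'$. Let $y$ be an admissible coordinate on $E_B$ with pole $d$. By Proposition \ref{prop:pencil}, an admissible coordinate for $A$ with pole $c$ restricts to $\alpha y^a+\beta$ on $E_B$, where $a=(\Phi_{A,c}\cdot E_B)\in p^\ZZ$. Since marked points go to marked points, $\alpha$ and $\beta$ lie in $\FF_{q_j}$. Thus $t_{c,j}$ restricts to $\alpha(y^{q_j}-y)^a$.

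In the same way, $t_{c',j}$ restricts to $\alpha'(y^{q_j}-y)^{a'}$. The exponents $a,a'$ are the corresponding coordinates of $R_{\delta(c,d)}\epsilon_j$ and $R_{\delta(c',d)}\epsilon_j$. They agree because $\delta(c,d)=\delta(c',d)$. Therefore $\lambda=\alpha'/\alpha\in\FF_{q_j}^\times$.
\qed

\subsection{The possible parameters}
Write $e^\circ$ for the prime-to-$p$ part of a positive integer $e$.

\begin{proposition}\label{prop:parameters}
Suppose $m_{ij}\geq 3$ and $q=q_i\leq q_j$. Then one of the following cases occurs. In the second and third row, the two entries of the pair $(e_{ij}^\circ,e_{ji}^\circ)$ may be interchanged.
$$
\begin{array}{llll}
\toprule
m_{ij}\quad & q_j\quad & (e_{ij}^\circ,e_{ji}^\circ)\qquad & \text{type}\\
\midrule
3&q&(1,1)&A_2\\
4&q&(1,2^\circ)&B_2\\
6&q&(1,3^\circ)&G_2\\
4&q^2&(1,\,q+1)&{}^2A_3\\
6&q^3&(1,\,q^2+q+1)&{}^3D_4\\
\bottomrule
\end{array}
$$
\end{proposition}

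\proof
Write $m=m_{ij}$. If $q_i=q_j$, then $e_{ij}e_{ji}=4q\cos^2(\pi/m)$. This equals $q,2q,3q$ for $m=3,4,6$, and is irrational for $m=8$. We obtain the first three rows.

Now suppose $q_i<q_j$, so that $m$ is even. Write $q_i=r^a$ and $q_j=r^b$ with coprime $a<b$, and put $[a]=(r^a-1)/(r-1)$. Lemma \ref{lem:constants} holds for both $x$ and $\alpha x$, so $\alpha^{\kappa_{ij}}\in\FF_{q_j}$ for all $\alpha\in\FF_{q_i}^\times$. In other words, $q_i-1$ divides $e_{ij}^\circ(q_j-1)$. As $\gcd(q_i-1,q_j-1)=r-1$, we find that $[a]$ divides $e_{ij}^\circ$. Likewise $[b]$ divides $e_{ji}^\circ$.

Put $s=r^{b-a}$. Then $e_{ij}e_{ji}=q_i(1+u+s)$, where $u\geq0$ and $u^2=0,\,s,\,2s$ for $m=4,6,8$. The number $u$ is rational. Hence it is zero or a positive power of $p$, and $u\leq s$. It follows that $[a][b]$ divides $e_{ij}^\circ e_{ji}^\circ=1+u+s$. On the other hand $2[b]\geq 2+2s>1+u+s$. So $a=1$ and $[b]=1+u+s$, that is, $u=r+\ldots+r^{b-2}$. This is zero or a power of $p$ only for $b=2$, where $m=4$, and for $b=3$, where $m=6$. These are the last two rows.
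\qed

\begin{corollary}\label{cor:model}
There is a Coxeter variety whose configuration is rational and has the same numbers $m_{ij}$, $q_i$ as $(Y,E)$, and the same $e_{ij}^\circ$ for all $m_{ij}\geq 3$.
\end{corollary}

\proof
The Coxeter diagram has at most one multiple bond, and $q_i$ is constant along simple bonds. If there is no multiple bond, take the split group with this diagram.

Suppose that there is a multiple bond, with $q_i=q_j$. Consider the two split groups obtained by orienting the bond in either way. For both, choose a Coxeter element in which the long root of the bond precedes the short one. By (C1), their strata of type $\{i,j\}$ are the same surface with the two types interchanged. By Propositions \ref{prop:coxeter} and \ref{prop:parameters}, one of the two has the required pair $(e_{ij}^\circ,e_{ji}^\circ)$.

If $q_i\neq q_j$, the pair is determined by $q_i$ and $q_j$. The possible parameters are $(q,\ldots,q,q^2)$ and $(q^2,\ldots,q^2,q)$ for the diagram $B_n$, then $(q,q,q^2,q^2)$ for $F_4$, and $(q,q^3)$ for $G_2$. They are realized by ${}^2D_{n+1}$, ${}^2A_{2n-1}$, ${}^2E_6$ and ${}^3D_4$.
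\qed

\section{Proof of the structure result}\label{sec:proof}

\subsection{The universal tower}
We first define a field that depends only on the numbers $q_i$ and $\kappa_{ij}$. Let $\Omega$ be an algebraic closure of the rational function field $k(z_1,\ldots,z_n)$, and $K\subset\Omega$ the perfect closure of that field. Consider the set
$$
\mathcal C=\prod_{i=1}^n\Omega^\times/\FF_{q_i}^\times.
$$
For $\tau\in\mathcal C$ and $x\in\Omega$ with $x^{q_i}-x\in\tau_i$, we call the element $\tau'$ with
$$
\tau'_i=\tau_i\,x^{-(q_i+1)}\qquad\text{and}\qquad\tau'_j=\tau_j\,x^{\kappa_{ij}}\quad(j\neq i)
$$
an \emph{$i$-neighbour} of $\tau$. Let $\mathcal C_0\subset\mathcal C$ be the smallest subset that contains the class of $(z_1,\ldots,z_n)$ and is closed under taking neighbours. Let $\Omega_0\subset\Omega$ be the perfect field generated over $K$ by all solutions of $x^{q_i}-x\in\tau_i$, for $\tau\in\mathcal C_0$ and $1\leq i\leq n$.

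Fix a chamber $c_0$ of $\Delta$. By Lemma \ref{lem:degree} there is a $k$-embedding $L\subset\Omega$ with $t_{c_0,i}=z_i$, and $[L:K]$ is a power of $p$.

\begin{lemma}\label{lem:tower}
The map $c\mapsto\tau(c)=(t_{c,1},\ldots,t_{c,n})$ is a bijection from the chambers of $\Delta$ to $\mathcal C_0$. It sends the chambers $i$-adjacent to $c$ onto the $i$-neighbours of $\tau(c)$. Moreover $\Omega_0\subset L$.
\end{lemma}

\proof
The solutions of $x^{q_i}-x\in\FF_{q_i}^\times t_{c,i}$ are exactly the admissible coordinates with pole $c$ for the $i$-panel of $c$. They lie in $L$, and Lemma \ref{lem:constants} gives the assertion on neighbours. Since $\Delta$ is gallery-connected, the image of $\tau$ is $\mathcal C_0$. Injectivity follows from Lemma \ref{lem:degree}(2).
\qed

\medskip
Now let $X$ be the Coxeter variety from Corollary \ref{cor:model}. All previous results apply to it, and we mark its data by the letter $X$. For $m_{ij}\geq3$, the ratio $\kappa_{ij}/\kappa_{ij}^X$ lies in $p^\ZZ$, and interchanging $i$ and $j$ inverts it. The Coxeter diagram is a tree, so there are $b_i\in p^\ZZ$ with $\kappa_{ij}=\kappa^X_{ij}b_j/b_i$ for all $i\neq j$.

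Replace the admissible coordinates and the polynomials for the $i$-panels of $X$ by their $b_i$-th powers. This preserves the equations $t=x^{q_i}-x$, and the relations in Lemma \ref{lem:constants} now hold on $X$ with the exponents $\kappa_{ij}$. Embed $L^X$ into $\Omega$ by sending the modified polynomials of the chamber fixed by $U^F$ to $z_1,\ldots,z_n$. Then Lemma \ref{lem:tower} holds for $X$, with the same $\mathcal C_0$ and $\Omega_0$. In particular, it identifies $\Delta$ with the building of $G^F$.

\begin{lemma}\label{lem:generate}
We have $L^X=\Omega_0$ and $[\Omega_0:K]=Q$.
\end{lemma}

\proof
The $p$-group $U^F$ preserves the divisors of the $z_i$, so it fixes the $z_i$. By (C2), the invariant field $(L^X)^{U^F}$ is the perfect closure of the function field of a torus. Suitable $p$-powers of the $z_i$ are units on this torus, hence scalar multiples of characters. The separable degree of an isogeny of tori is prime to $p$, so $[(L^X)^{U^F}:K]$ is prime to $p$. Since $[L^X:K]$ is a power of $p$, we conclude that $(L^X)^{U^F}=K$. Thus $L^X$ is Galois over $K$, with group $U^F$ of order $Q$.

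An element of $U^F$ that acts trivially on $\Omega_0$ fixes all $\tau(c)$. So it fixes all chambers, and is the identity.
\qed

\subsection{Conclusion}
\emph{Proof of Theorem \ref{thm:main}.}
We have $p>1$ by Proposition \ref{prop:marked}. The two lemmas give $L^X=\Omega_0\subset L$, an extension of $p$-power degree. Choose a power $N$ of $p$ such that $k(X)^N\subset k(Y)$, and such that $X$ and all $D_v$ are defined over $\FF_N$. Then $k(X)^N$ is the function field of the Frobenius twist $X^{(N)}\simeq X$. We obtain a dominant rational map $h\colon Y\dashrightarrow X$ whose degree is a power of $p$.

By construction, each admissible coordinate on $X$ pulls back to a power of an admissible coordinate on $Y$, with exponent in $p^\ZZ$ and with the same pole and zero. So $f_P^X\circ h$ is a morphism for every panel $P$, and its marked fibres have the same supports as those of $f_P$.

We claim that the product $X\to\prod_P\PP^1$ of all pencils is finite. Let $Z\subset X$ be an irreducible curve, and $\sigma$ the set of $v$ with $Z\subset D_v$. The open strata are affine, so $Z$ meets some $D_v$ with $v\notin\sigma$. Choose a chamber $c\supset\sigma\cup\{v\}$, and put $P=c\smallsetminus\{v\}$. Then $\Phi^X_{P,c}$ contains $D_v$, but no component indexed by $\sigma$. So $Z$ meets this fibre without lying in it, and $f_P^X$ is non-constant on $Z$. This proves the claim. It follows that the closure of the graph of $h$ is finite and birational over the normal variety $Y$. Hence $h$ is a morphism, and it is surjective.

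Both boundaries are the unions of all marked fibres, so $h^{-1}(D)=E$. By Lemma \ref{lem:degree}(2), applied first to a chamber opposite to $c$ and then to $c$, we have $h(E_c)=D_c$ for all chambers $c$. The irreducible set $h(E_v)$ lies in some $D_u$. Any such $u$ belongs to all chambers containing $v$, so $u=v$. Since $h^{-1}(D_v)$ is a union of components of $E$, it equals $E_v$. This proves (1).

Suppose now that $\Pic(Y)$ has no element of order $p$. The divisor $a_i^{-1}T_{c_0,i}$ is integral by Lemma \ref{lem:degree}(1), and some $p$-power multiple of it is principal. So it is principal, and $z_i^{1/a_i}\in k(Y)$. By Lemma \ref{lem:degree}(3), the field $k(Y)$ has degree $Q$ over $K_1=k(z_1^{1/a_1},\ldots,z_n^{1/a_n})$. Its separable degree is $[L:K]\geq[\Omega_0:K]=Q$. Thus $k(Y)$ is separable over $K_1$, and $L=\Omega_0=L^X$. So $k(X)\subset k(Y)$ is purely inseparable, and $k(Y)$ is the separable closure of $K_1$ in $\Omega_0$. This description involves only the numbers $m_{ij},q_i,e_{ij}$.
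\qed

\medskip
Theorem \ref{thm:A} follows together with Propositions \ref{prop:inequality}, \ref{prop:zero} and \ref{prop:parameters}, and Theorem \ref{thm:C} together with Proposition \ref{prop:coxeter}. We close with the two configurations mentioned in the introduction.

\begin{corollary}
Suppose that a smooth projective surface $Y$ contains a simple normal crossing configuration of smooth rational $(-2)$-curves, whose dual graph is the Tutte--Coxeter graph or the incidence graph of the projective plane of order four. Then $p=2$. If $\Pic(Y)$ has no element of order two, then $Y$ is birational to the supersingular K3 surface with Artin invariant one.
\end{corollary}

\proof
In both cases $\theta_{12}=4$, so the configuration is extremal by Proposition \ref{prop:inequality}. Proposition \ref{prop:marked} gives $p=2$. The K3 surface in question contains the first configuration by \cite{GS}, Section 6, and the second by \cite{DK}. Its Picard group is torsion-free, so Theorem \ref{thm:main}(2) applies to both surfaces.
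\qed

\medskip
The characterization in \cite{GS} needs only twenty-two of the thirty curves and works over arbitrary fields, but it assumes that $Y$ is $K$-trivial. In the corollary, the birational type of $Y$ is part of the conclusion.

\end{document}
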